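\documentclass[12pt]{amsart}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Integer}{\mathbb{Z}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\begin{document}

\title[Detecting a word in a subgroup of sublinear index]{Detecting a Word in the Homology of a Subgroup of Sublinear Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an element of length $n$ in a finitely generated free
group, if it is not a proper power, belongs to a basis of a subgroup of
index at most $n^{2/3+o(1)}$. It follows that every non-trivial element
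of length $n$ lies outside a subgroup of index at most $n^{2/3+o(1)}$,
and that every law for the symmetric group on $m$ letters has length at
least $m^{3/2-o(1)}$. The proof constructs a small graph immersion
carrying the word, in which many subwords share the same random
covering graph.
\end{abstract}
\maketitle

Free groups are residually finite, and the proof by covering graphs
\cite{Hall, Stallings} is quantitative: a reduced word of length $n$
labels a path with distinct ends in a graph with $n+1$ vertices, and
this graph can be completed to a cover. How much smaller the cover can
be made is a long-standing question. Equivalently, one asks for the
length of the shortest \emph{law} for the symmetric group $\Sym(m)$,
that is, of the shortest non-trivial reduced word which is satisfied
identically in $\Sym(m)$. The known laws have quasi-polynomial length
\cite{KozmaThom}, while the lower bound has remained linear in $m$. In
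this paper we improve the lower bound by a power of $m$.

Let $F$ be a free group with a fixed finite basis $A$, and write
$\abs{w}$ for the length of $w \in F$. An element of a free group is
\emph{primitive} if it belongs to some basis. Throughout, $C$ denotes a
positive constant which depends only on the rank of $F$ and which may
change from one occurrence to the next.

\begin{thm}[Main Theorem]\label{Main}
Let $n \geq 2$, and let $w \in F$ be a non-trivial element of length at
most $n$ which is not a proper power. There exists a subgroup
$H \leq F$ such that $w$ is a primitive element of $H$ and
\begin{equation*}
[F:H] \leq n^{2/3} e^{C\sqrt{\log n}}.
\end{equation*}
In particular, $w$ has non-zero image in the abelianisation of $H$.
\end{thm}

\begin{cor}\label{Laws}
For $n \geq 2$, each non-trivial $w \in F$ of length at most $n$ lies
outside some subgroup of index at most $n^{2/3} e^{C\sqrt{\log n}}$.
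For $m \geq 2$, each law for $\Sym(m)$ in $F$ has length at least
\begin{equation*}
m^{3/2} e^{-C\sqrt{\log m}}.
\end{equation*}
\end{cor}

We compare these statements with earlier work. The best general bound
known to us is the following.

\begin{thm}[Buskin \cite{Buskin}]
Each non-trivial $w \in F$ lies outside some subgroup of index at most
$\abs{w}/2+2$. Hence each law for $\Sym(m)$ has length at least
$2m - O(1)$.
\end{thm}

\noindent Bogopolski asked whether an index of order $\log\abs{w}$
always suffices, and Bou-Rabee and McReynolds \cite{BouRabeeMcReynolds}
showed that it does not. Kozma and Thom \cite{KozmaThom} constructed
laws for $\Sym(m)$ of length $\exp(O(\log^4 m \log\log m))$. For words
of the special form $uv^{-1}$, with $u$ and $v$ positive and of equal
length $n$, Robson \cite{Robson} showed that index $O(\sqrt{n})$
suffices; we make no positivity assumption. The least index of a
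subgroup in which $w$ is primitive is the \emph{primitivity index} of
Gupta and Kapovich \cite{GuptaKapovich}, who gave the upper bound
$\abs{w}$. The Main Theorem shows that this index is also sublinear. We
do not claim that the exponent $2/3$ is optimal.

Our starting point is the method by which Piggott \cite{Piggott}
detects the growth of a polynomially growing automorphism in the
homology of a subgroup of finite index. A path is invisible in homology
when its winding is cancelled by unwinding, and Piggott sends the two
to different sheets of a cover. He cuts the path into pieces and
carries each piece by an immersion, whose ends are detached so that the
immersions can be joined. Periodic subpaths are carried by circles,
periodicity limits the folding between them, and Stallings' Algorithm
completes the result to a cover. We follow this plan, but we must also
count vertices. The new observation is that many pieces may be carried
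by \emph{the same} immersion. They may even enter and leave it by the
same edges, provided that the words which precede them are different,
and likewise the words which follow them: folding then produces a tree
in which the pieces part company.

The shared immersions are obtained from random covers, and we need a
path to avoid its own ends for a time almost equal to the degree of the
cover. Call a non-trivial path \emph{clean} if it visits each of its
initial and terminal vertices only once.

\begin{thm}[The Clean Path Theorem]\label{Clean}
Let the elements of $A$ act on $\{1, \dots, b\}$ by independent
uniformly random permutations, and let $u$ be a reduced word of length
$k \geq 1$. The path labelled $u$ from a uniformly random point fails
to be clean with probability at most $10\, k \log_2(2k)/b$.
\end{thm}

\noindent The usual argument, which exposes the path one edge at a
time, gives a bound of order $k^2/b$ (compare \cite{Eberhard}). Our
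proof uses a switching, a standard device in the theory of random
graphs \cite{McKay}, inside an induction on $k$.

The paper is arranged as follows. In $\S$\ref{Words} we collect some
facts about periodic words. In $\S$\ref{Graphs} we discuss immersions,
prove the Clean Path Theorem and show how several paths may share a
cover. In $\S$\ref{Translating} we reduce the Main Theorem to a
statement about graphs, the Small Immersion Theorem. In $\S$\ref{Rows}
we show how to distribute subwords among a few covers. We apply this
twice, first to the word itself ($\S$\ref{First}) and then to the
periodic paths which the first application leaves behind
($\S$\ref{Second}).

\section{Periodic words}\label{Words}

Fix an integer $\lambda \geq 1$. We call a word \emph{periodic} if it
has a period at most $\lambda$, and \emph{aperiodic} otherwise. Thus
words of length at most $\lambda$ are periodic, as are subwords and
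inverses of periodic words. The theorem of Fine and Wilf
\cite{FineWilf} states that a word of length at least $p+q$ with
periods $p$ and $q$ has period $\gcd(p,q)$.

\begin{lem}[Properties of periodic words]\label{Periodic}
The following properties hold:
\begin{enumerate}
\item[(P1)] if two periodic subwords of a word overlap in at least
$2\lambda$ letters, then their union is periodic;
\item[(P2)] a periodic reduced word of length at least $2\lambda$ can be
extended by one letter, on a given side, to a periodic word in exactly
one way, and the extension is reduced;
\item[(P3)] two occurrences of an aperiodic word begin more than
$\lambda$ letters apart.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that words with periods $p, q \leq \lambda$ have a common
subword of length $2\lambda$. This subword has period $\gcd(p,q)$ and
contains a full period of each word, so both words have period
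$\gcd(p,q)$. This gives (P1) and the uniqueness in (P2). A periodic
extension exists, and each pair of adjacent letters in it already
occurs in the original word. Finally, if two occurrences of a word
begin $\delta \leq \lambda$ letters apart, then the word has period
$\delta$.
\end{proof}

\section{Immersions and covers}\label{Graphs}

\subsection{Graphs}

Our graphs are finite. Each directed edge is labelled by a letter of
$A^{\pm 1}$, the reverse edge is labelled by the inverse letter, and
morphisms preserve labels. A graph is an \emph{immersion} if no two
edges leaving a vertex have the same label, and a \emph{cover} if each
letter labels exactly one edge leaving each vertex. The \emph{degree}
of a cover is its number of vertices. A cover is the same thing as an
action of $F$ on a finite set, and need not be connected.

\begin{lem}[Stallings' Algorithm \cite{Hall, Stallings}]\label{Stallings}
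Let $\Gamma$ be a connected immersion with $m$ vertices. The labelling
identifies the fundamental group of $\Gamma$, at any vertex, with a free
factor of a subgroup of index $m$ in $F$.
\end{lem}

\begin{proof}
Each element of $A$ defines a partial injection of the vertex set.
Extend each of these to a permutation. The result is a connected cover
of degree $m$ which contains $\Gamma$ as a subgraph.
\end{proof}

\begin{lem}\label{Primitive}
Let $\gamma$ be a closed path in a connected graph $\Gamma$. Suppose
that one of the following holds:
\begin{enumerate}
\item $\gamma$ crosses some edge exactly once;
\item $\gamma = (f x f' y)^i f v$, where $i \geq 0$, the edges $f$ and
$f'$ are geometrically distinct, $f x f' y$ is a closed path, and the
paths $x$, $y$ and $v$ cross neither $f$ nor $f'$.
\end{enumerate}
Then $\gamma$ is primitive in the fundamental group of $\Gamma$.
\end{lem}

\begin{proof}
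In Case (1) the edge does not separate $\Gamma$, so some maximal tree
avoids it. In the corresponding basis, one generator appears in
$\gamma$ exactly once. In Case (2) the paths $x$, $y$ and $v$ join the
ends of $f$ and $f'$ to one another, so some maximal tree avoids both
edges. In the corresponding basis we may replace $f'$ by
$g = f x f' y$, and then replace $f$ by $g^i f v$.
\end{proof}

\subsection{Clean paths in random covers}

\begin{proof}[{\bf Proof of the Clean Path Theorem}]
Let $\epsilon(u)$ be the probability in question. If $k=1$ then
$\epsilon(u) = 1/b$. If $k=2$ then each edge of the path is a loop with
probability $1/b$, and the path is closed with probability at most
$2/b$, so $\epsilon(u) \leq 4/b$.

Let $k \geq 3$ and write $u = u_1 a u_2$, where $a$ is a letter and
$u_1$ and $u_2$ are non-empty. Choose a cover $\sigma$ and points $x$
and $y'$, independently and uniformly. Let $P_1$ be the path labelled
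$u_1 a$ from $x$, and let its last edge run from $y$ to $z$. Let $P_2$
be the path labelled $a u_2$ from $y'$, let its first edge end at $z'$,
and let $x'$ be its terminal vertex. Call $(\sigma, x, y')$
\emph{good} if $P_1$ and $P_2$ are clean, $P_1$ avoids $y'$ and $x'$,
and $P_2$ avoids $x$ and $z$. Given $\sigma$ and $x$, each of $y'$ and
$x'$ is uniformly distributed. Given $\sigma$ and $y'$, each of $x$ and
$z$ is uniformly distributed. The two paths together visit at most
$k+3$ vertices, counted with multiplicity. Hence the triple fails to be
good with probability at most
\begin{equation}\label{Recurrence}
\epsilon(u_1 a) + \epsilon(a u_2) + 2(k+3)/b.
\end{equation}

For a good triple, obtain $\sigma'$ from $\sigma$ by replacing the
$a$-edges $y \to z$ and $y' \to z'$ with $a$-edges $y \to z'$ and
$y' \to z$. The part of $P_1$ labelled $u_1$ visits neither $z$ nor
$y'$, and the same is true of the part of $P_2$ labelled $u_2$. These
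parts therefore survive in $\sigma'$, where the edge $y \to z'$ joins
them into a clean path labelled $u$ from $x$. Moreover,
$(\sigma', x, y')$ determines $\sigma$, because $y$ is the end of the
path labelled $u_1$ from $x$ in $\sigma'$. The map
$(\sigma, x, y') \mapsto (\sigma', x, y')$ is thus injective on good
triples, and so (\ref{Recurrence}) is an upper bound for $\epsilon(u)$.

Let $E(\kappa)$ be the largest value of $b\,\epsilon(u)$ over reduced
words of length $\kappa+1$. Taking $a$ to be a middle letter, and using
$2(k+3) \leq 6(k-1)$, we obtain
\begin{equation*}
E(1) \leq 4, \qquad
E(\kappa) \leq E(\lfloor \kappa/2 \rfloor) + E(\lceil \kappa/2 \rceil) + 6\kappa
\quad (\kappa \geq 2).
\end{equation*}
By induction $E(\kappa) \leq \kappa(4 + 6\lceil \log_2 \kappa \rceil)$,
which is at most $10\,k\log_2(2k)$ when $k = \kappa+1$.
\end{proof}

\subsection{Sharing a cover}

\begin{defn}[Cores and collars]
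A \emph{core} in an immersion $\Gamma$ is a non-trivial embedded path,
all of whose vertices have valence two in $\Gamma$. Its initial and
terminal vertices are its \emph{entry} and \emph{exit}. Let $v$ be one
of these. A \emph{collar} at $v$ is a non-trivial subtree $N$ which
meets the core only in $v$ and has the following property. Call the
leaves of $N$ other than $v$ its \emph{tips}. Then $N$ contains every
edge of $\Gamma$ at each of its vertices which is not a tip, except for
the edge of the core at $v$. The \emph{keys} of $v$ are the labels of
the reduced paths in $N$ from $v$ to the tips.
\end{defn}

\begin{lem}[The Sharing Lemma]\label{Sharing}
Let $\Gamma$ be an immersion containing some disjoint cores, with a
collar at each entry and exit. Suppose that the collars are disjoint
and that each meets the cores in just one vertex. Suppose further that
the cores are divided into groups, and that for each group there are a
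cover $\Sigma$ and vertices $\alpha, \omega \in \Sigma$ such that:
\begin{enumerate}
\item[(S1)] the label of each core in the group labels a clean path
from $\alpha$ to $\omega$;
\item[(S2)] no key of one entry in the group is a prefix of, or equal
to, a key of another entry in the group, and likewise for exits.
\end{enumerate}
Then there is a surjective morphism from $\Gamma$ to an immersion
$\Gamma'$ with the following properties:
\begin{enumerate}
\item an edge outside the cores and collars is identified with no other
edge;
\item the number of images of interior vertices of cores is at most the
sum of the degrees of the covers;
\item the collars map onto disjoint rooted trees, at most $4\abs{A}$
for each group. Each tree is a union of paths from its root labelled by
keys, and only its root and the images of tips meet edges outside it.
\end{enumerate}
\end{lem}

\begin{proof}
Consider one group, and map each of its cores to the clean path given
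by (S1). Identify two edges of these cores, or two of their interior
vertices, whenever they have the same image in $\Sigma$. No interior
vertex maps to $\alpha$ or $\omega$. Hence the effect on the entries is
to identify those whose cores begin with the same letter, and the
effect on the exits is to identify those whose cores end with the same
letter. Call the resulting vertices \emph{roots}. Since $\Sigma$ is a
cover, the new graph is an immersion except possibly at the roots.

Each root meets just one edge coming from the cores. The label of this
edge differs from the first letter of each key at that root, because
$\Gamma$ is an immersion. Fold together the collars at the root, by
identifying paths from the root which have the same label. The result
is a tree. By (S2), each tip remains a leaf of this tree and is
identified with no other vertex. The collars meet the rest of the graph
only at the root and the tips, so no further folding is possible. Doing
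this for each root of each group gives $\Gamma'$.
\end{proof}

\section{Reducing the Main Theorem}\label{Translating}

\subsection{The Small Immersion Theorem}

\begin{thm}[The Small Immersion Theorem]\label{Small}
Let $w$ be a cyclically reduced word of length $n \geq 2$ which is not
a proper power. There is a connected immersion with at most
$n^{2/3}e^{C\sqrt{\log n}}$ vertices in which a cyclic permutation of
$w$ labels a closed path that is primitive in the fundamental group.
\end{thm}

\begin{proof}[{\bf Deduction of the Main Theorem and Corollary \ref{Laws}}]
The conclusion of the Main Theorem is invariant under conjugation, so
we may assume that $w$ is cyclically reduced. If $\abs{w}=1$ we take
$H=F$. Otherwise we apply the Small Immersion Theorem and Lemma
\ref{Stallings}, noting that a primitive element of a free factor is
primitive.

For the corollary, write $w = u^k$, where $u$ is not a proper power.
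Then $\abs{u} \leq n$ and $k \leq n$. Let $H$ be the subgroup given by
the Main Theorem for $u$. By Chebyshev's estimate, each positive
integer $N$ is coprime to some prime which is at most $C\log(2N)$; let
$p$ be such a prime for $k$. There is a homomorphism
$H \to \Integer/p\Integer$ which sends $u$ to $1$. Its kernel omits $w$
and has index $p[F:H]$, and the factor $p$ may be absorbed by
increasing $C$.

A law for $\Sym(m)$ lies in every subgroup of index at most $m$. If it
has length $n$, then $m < n^{2/3}e^{C\sqrt{\log n}}$. So either
$n \geq m^2$, or $\log n \leq 2 \log m$ and
$n \geq m^{3/2}e^{-C\sqrt{\log m}}$.
\end{proof}

\subsection{Some parameters}

It remains to prove the Small Immersion Theorem. The circle labelled
$w$ has $n$ vertices, so by increasing $C$ we may assume that $n$ is
large. For the rest of the paper we set
\begin{equation*}
\lambda := \lceil n^{1/3} \rceil, \qquad
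L := \lceil n^{2/3} \rceil, \qquad
X := \lceil e^{\sqrt{\log n}} \rceil,
\end{equation*}
and the word `periodic' refers to this value of $\lambda$.

\section{Distributing subwords among covers}\label{Rows}

A \emph{position} in a word is a vertex of the line which it labels.

\begin{defn}[Rows]
A \emph{row} is a finite sequence of intervals in a reduced word,
called \emph{sites}, listed from left to right. Each site has length at
least $20\lambda$, and consecutive sites either overlap in fewer than
$2\lambda$ letters or are separated by a \emph{gap} of fewer than
$60\lambda$ letters (possibly none). A position in a site is
\emph{admissible} if it is at distance at least $5\lambda$ from both
ends of the site. The \emph{size} of a row is its number of admissible
positions. A \emph{span} is a non-empty sequence of consecutive sites
in a row.
\end{defn}

A site of length $k$ has at least $k/2$ admissible positions, and its
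length together with that of the following gap is at most $4k$. Hence
the distance between two admissible positions in a row is at most eight
times the size of the row.

\begin{defn}[Key systems]
A \emph{key system} for a collection of rows assigns to each admissible
position one or two words called its \emph{forward keys}, and one or
two words called its \emph{backward keys}. We require that no key be a
proper prefix of another. The system has \emph{frequency} at most
$\Theta$ if no word is a forward key of more than $\Theta$ positions,
and no word is a backward key of more than $\Theta$ positions.
\end{defn}

\begin{lem}[The Distribution Lemma]\label{Distribution}
Consider $s \leq n$ rows, each of size at most $2L$, with a key system
of frequency at most $\Theta$. We may choose disjoint spans, and
admissible positions $j < j'$ in the first and last sites of each span,
so that the following properties hold. Call $j$ the entry and $j'$ the
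exit of the span, and call a site retained if it lies in no span.
\begin{enumerate}
\item[(D1)] There are $J \leq 2Xs$ spans and at most $2J$ retained
sites. Each site which is next to a span in its row is retained.
\item[(D2)] The spans are divided into non-empty groups. For each group
there is a cover with vertices $\alpha$ and $\omega$ in which, for each
span in the group, the word from the entry to the exit labels a clean
path from $\alpha$ to $\omega$. Within a group, no two entries have a
common backward key and no two exits have a common forward key.
\item[(D3)] The sum of the degrees of the covers is at most
$C X^2 (L+\Theta) \log^4 n$.
\item[(D4)] If the cover of a span has degree $b$, then its entry and
exit lie within distance $\min\{b, L\} + 5\lambda$ of the left and
right ends of the span, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L_k := \lceil L/X^k \rceil$, and let $R$ be the least integer with
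$L_R = 1$. Then $L_{k-1} \leq X L_k$, $R \leq \sqrt{\log n}+1$ and
$2^R \leq 2X$. We work in rounds $k = 1, \dots, R$. At the start of
round $k$ each current row will have size at most $2L_{k-1}$.

Put $D := L_k$, and call a current row \emph{active} if its size is at
least $2D$. An \emph{option} consists of an active row, one of its
first $D$ admissible positions $j$ and one of its last $D$ admissible
positions $j'$. Thus $j<j'$, and the word between them has length at
most $\Lambda := 16XD$. Let
\begin{equation*}
b := \lceil 20 \Lambda \log_2(2\Lambda) \rceil \leq C X D \log n.
\end{equation*}
Given a cover of degree $b$ and vertices $\alpha$ and $\omega$, say
that an option is \emph{realised} if its word labels a clean path from
$\alpha$ to $\omega$. Choose the cover, $\alpha$ and $\omega$
independently and uniformly. By the Clean Path Theorem, each option is
realised with probability at least $1/(2b)$. Hence, given any $t$
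active rows, some choice realises at least $tD^2/(2b)$ of their
options. Fix such a choice.

Two realised options cannot have the same $j$, since the longer path
would visit $\omega$ twice. They cannot have the same $j'$, since the
longer path would visit $\alpha$ twice. Now select realised options one
at a time. After each selection, remove from consideration the options
in the same row, those whose $j$ shares a backward key with the
selected $j$, and those whose $j'$ shares a forward key with the
selected $j'$. This removes at most $D + 4\Theta$ realised options. We
therefore select options in at least $\delta t$ different rows, where
\begin{equation*}
\delta := \frac{D^2}{2b(D+4\Theta)}.
\end{equation*}
These options form one group. Repeat the process with the active rows
which have not yet been served. There are at most $2Xn$ rows, so at
most $C\delta^{-1}\log n$ groups are needed to serve them all. The sum
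of the degrees of the covers used in this round is at most
\begin{equation*}
C b\, \delta^{-1} \log n \leq C X^2 (L+\Theta) \log^3 n.
\end{equation*}

In each active row, take as a span the sites from the one containing
$j$ to the one containing $j'$. Retain the site on each side of the
span, where there is one. The sites to the left of all these form a new
row, as do the sites to the right, and each new row has size at most
$D$. These replace the active row. Every current row now has size at
most $2L_k$, and the number of rows has at most doubled. This completes
the round.

After round $R$ the rows have size at most two, so they contain no
sites. The number of spans is at most $(2^R-1)s$, and (D1) and (D2)
follow. Summing over the rounds gives (D3). Finally, an entry is among
the first $D$ admissible positions of its site and an exit is among the
last $D$, where $D \leq \min\{b,L\}$. This gives (D4).
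\end{proof}

\section{The first stage: the word}\label{First}

Let $w$ be as in the Small Immersion Theorem, and let $W$ be the
bi-infinite word $\cdots www \cdots$. Everything we construct in $W$ is
invariant under the shift by $n$. We count modulo this shift, and so
regard our constructions as lying on the circle labelled $w$.

\subsection{Runs and blocks}

A periodic subword of $W$ has length less than $n + \lambda$.
Otherwise, by the theorem of Fine and Wilf, $w$ would have a period
which properly divides $n$, and would be a proper power.

A \emph{run} is a maximal periodic interval of $W$ of length at least
$20\lambda$. By (P1), distinct runs overlap in fewer than $2\lambda$
letters. In each maximal interval which shares no letter with a run (or
in the whole circle, if there are no runs), place as many consecutive
intervals of length $60\lambda$ as will fit, and call them
\emph{blocks}. Each subword of length $20\lambda$ in a block is
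aperiodic. The runs and blocks are our \emph{sites}. They are
cyclically ordered, and consecutive sites overlap or are separated as
in the definition of a row. No letter lies in more than two sites, so
the sum of their lengths is at most $2n$.

\subsection{Keys}

Let $j$ be an admissible position in a site, and let $p$ be the left
end of the next site $S'$. Then $j<p$. We define one or two infinite
words, the \emph{forward rays} at $j$. The first is the part of $W$ to
the right of $j$. The second is defined only when $S'$ is a run: read
$W$ from $j$ to $p$, and then read backwards along the periodic
extension of $S'$ to the left of $p$, inverting each letter. The second
ray is reduced because, by the maximality of $S'$, the letter of $W$
before $p$ differs from that of the extension. The \emph{forward keys}
of $j$ are the shortest aperiodic prefixes of its forward rays.
Backward rays and keys are defined by applying the same definitions to
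$W^{-1}$.

\begin{lem}[Properties of keys]\label{Keys}
The following properties hold:
\begin{enumerate}
\item the forward keys of $j$ exist, and they extend beyond $p$ by at
most $20\lambda$ letters if $S'$ is a block, and by at most $2\lambda$
letters if $S'$ is a run; similarly for backward keys;
\item every proper prefix of a key is periodic;
\item the keys form a key system of frequency at most $5n/\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Property (1) is clear if $S'$ is a block. Suppose that $S'$ is a run,
and let $c$ and $d$ be the letters of $W$ before and after $p$. In each
ray, the $2\lambda$ letters after $p$ form a periodic word, and by (P2)
only one letter extends this word periodically to the left. For the
first ray this letter is not $c$, by the maximality of $S'$. For the
second ray it is $d^{-1}$, which is not $c$ because $W$ is reduced.
This proves (1).

Property (2) holds by definition, and implies that no key is a proper
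prefix of another. By (P3), a given aperiodic word begins the first
forward ray of at most $n/\lambda$ positions. The second forward rays
at the positions in a site $S$ are suffixes of a single word. So, by
(P3) again, the given word begins at most
$\abs{S}/\lambda + 1 \leq 2\abs{S}/\lambda$ of them. Summing over the
sites gives at most $4n/\lambda$ further positions. The same count
applies to backward keys.
\end{proof}

\subsection{Choosing the spans}

Retain one site. Proceed around the circle, adding sites to a row for
as long as its size remains at most $L$. When the next site would make
the size exceed $L$, retain that site and begin a new row after it.
There are at most $n$ admissible positions, so this produces at most
$n/L+1$ retained sites and at most $n/L+1$ rows.

Apply the Distribution Lemma to these rows and the keys above. From now
on, the retained sites include those which it provides. Each site is
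retained or lies in a span, and the sites on both sides of a span are
retained. Let $J_1$ be the number of spans and let $B_1$ be the sum of
the degrees of the covers. Then
\begin{equation}\label{FirstBounds}
J_1 \leq C X n^{1/3}, \qquad B_1 \leq C X^2 n^{2/3} \log^4 n,
\end{equation}
and there are at most $C X n^{1/3}$ retained sites.

\subsection{Carrying the retained runs by circles}

\begin{lem}\label{Modulus}
Let $S$ be a run with length $k$ and least period $q$. There is a
multiple $\ell$ of $q$ such that $\ell \leq C\lambda\log n$ and
\begin{equation*}
k = i\ell + \rho, \qquad i \geq 0, \qquad
20\lambda \leq \rho \leq \ell - 20\lambda.
\end{equation*}
\end{lem}

\begin{proof}
Consider the integers $h$ with $\abs{hq-k} < 20\lambda$. They are
positive, each is at most $3n$, and there are at most $41\lambda/q$ of
them. By Chebyshev's estimate, some prime $p \leq C(\lambda/q)\log n$
divides none of them. Take $\ell := pq$. No multiple of $\ell$ is at
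distance less than $20\lambda$ from $k$.
\end{proof}

\begin{con}[The immersion $\Gamma_0$]\label{Wrap}
Begin with the circle labelled $w$. For each retained run $S$, with
$i$, $\ell$ and $\rho$ as in Lemma \ref{Modulus}, do the following.
Shorten $S$ to length $\rho$ by deleting $i\ell$ consecutive letters,
leaving at least $10\lambda$ letters at each end. Then attach a
\emph{return arc} of length $\ell-\rho$, running from the right end of
$S$ to its left end and labelled by the periodic continuation of $S$.
The shortened run and its return arc form a circle of length $\ell$.
Let $\Gamma_0$ be obtained by folding the resulting graph until it is
an immersion.
\end{con}

Very little folding takes place. The shortened cyclic word is reduced,
since we delete only whole periods. By the maximality of runs, a return
arc does not fold with the shortened cyclic word. Two ends of return
arcs meet only where one retained run ends and a retained run begins.
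Let $c$ and $d$ be the letters of $W$ before and after such a position.
If the labels of the two arcs, read away from this position, agreed for
$2\lambda$ letters, then (P2) would give $c = d^{-1}$. So the arcs fold
along fewer than $2\lambda$ edges. Since each arc has length at least
$20\lambda$, the folds at its two ends do not interfere, and there is
no other folding.

The word $w$ labels a closed path $\gamma_0$ in $\Gamma_0$. It follows
the shortened cyclic word, and makes $i$ additional circuits of the
circle of each retained run.

\begin{con}[The immersion $\Gamma_1$]\label{GammaOne}
For each span, the path from its entry to its exit is a core in
$\Gamma_0$. Indeed, return arcs are attached only at the ends of
retained runs, and these are never within $3\lambda$ of a core.

Let $j'$ be the exit of a span and let $S'$ be the next site, which is
retained. From $j'$ the graph $\Gamma_0$ continues without branching to
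the left end of $S'$. If $S'$ is a block, it continues along $S'$. If
$S'$ is a run, it divides into the two directions around the circle of
$S'$, and neither of these branches again within $18\lambda$ edges. By
Lemma \ref{Keys} (1), the paths from $j'$ labelled by its forward keys
therefore form a collar, whose keys are exactly those words. In the
same way the backward keys define a collar at each entry.

Each end of a retained site is approached by at most one collar. A
collar enters a block by at most $20\lambda$ edges, and the circle of a
run by at most $2\lambda$ edges in each direction. Hence the collars
are disjoint, and each meets the cores in one vertex. Property (D2) and
Lemma \ref{Keys} (3) give (S1) and (S2). Let $\Gamma_1$ be the
immersion provided by the Sharing Lemma.
\end{con}

\begin{lem}\label{Outside}
At most $C X n^{2/3}\log n$ edges of $\Gamma_0$ lie outside the cores
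and collars.
\end{lem}

\begin{proof}
If an entry or exit lies in a run, then its collar contains all of that
run on the side away from the core, because keys are aperiodic. So an
edge outside the cores and collars belongs to one of the following: a
retained block; the circle of a retained run; a gap next to a retained
site; or a block containing an entry or exit. There are at most
$C X n^{1/3}$ such pieces, each of length at most $C\lambda\log n$.
\end{proof}

\section{The second stage: the periodic paths}\label{Second}

The only large parts of $\Gamma_1$ are the rooted trees formed from the
collars. Recall that each tree belongs to a group of spans, and hence
to a cover. If this cover has degree $b$, then by (D4) and Lemma
\ref{Keys} (1) the tree has depth at most
\begin{equation}\label{Depth}
\min\{b, L\} + 85\lambda.
\end{equation}
The trees have at most $4J_1$ tips in total. Cutting them at their
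roots and at their vertices of valence at least three therefore
produces at most $8J_1$ paths. Direct these paths away from the roots,
remove the last edge of each, and call the results \emph{limbs}. By
Lemma \ref{Sharing} (3), the interior vertices of a limb have valence
two in $\Gamma_1$.

\begin{lem}\label{LimbFrequency}
A word $y$ of length $2\lambda$ occurs at most
$C X^2 n^{2/3}\log^4 n$ times in the labels of the limbs.
\end{lem}

\begin{proof}
Consider an occurrence of $y$ in a limb of a given tree. The path from
the root to the end of this occurrence is labelled by a proper prefix
of a key. Its label is therefore periodic, and ends with $y$. By (P2),
such a label is determined by its length. Thus the tree contains at
most one occurrence ending at each depth. There are at most $J_1$
groups and at most $4\abs{A}$ trees for each. By (\ref{Depth}), the
number of occurrences is at most $4\abs{A}(B_1 + 85\lambda J_1)$, and
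(\ref{FirstBounds}) completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of the Small Immersion Theorem}]
Divide each limb into as many consecutive sites of length $20\lambda$
as will fit. These sites form a row, whose size is at most
$L + 85\lambda \leq 2L$ by (\ref{Depth}). Define the forward key of an
admissible position to be the next $2\lambda$ letters, and its backward
key to be the inverse of the previous $2\lambda$ letters. All keys have
the same length, so this is a key system, and Lemma \ref{LimbFrequency}
bounds its frequency. Apply the Distribution Lemma to these rows, of
which there are at most $8J_1$. The number $J_2$ of spans and the sum
$B_2$ of the degrees of the covers satisfy
\begin{equation*}
J_2 \leq C X^2 n^{1/3}, \qquad B_2 \leq C X^4 n^{2/3}\log^8 n.
\end{equation*}

Each span determines a core in $\Gamma_1$. At its entry and exit we
take as collars the paths of length $2\lambda$ leading away from the
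core. They lie inside the first and last sites of the span, so they are
disjoint, and (D2) gives (S1) and (S2). Let $\Gamma_2$ be the immersion
provided by the Sharing Lemma. It is connected, being a quotient of
$\Gamma_0$.

We count the vertices of $\Gamma_2$. The interior vertices of the cores
of the two stages contribute at most $B_1 + B_2$. Every other vertex is
an end of the image of an edge of one of the following two kinds:
\begin{itemize}
\item an edge of $\Gamma_0$ counted in Lemma \ref{Outside};
\item an edge of one of the rooted trees in $\Gamma_1$ which lies in no
core of the second stage.
\end{itemize}
An edge of the second kind lies in one of the at most $2J_2$ retained
sites of the second stage, or in the first or last site of a span, or
among the last $20\lambda$ edges of one of the $8J_1$ paths from which
the limbs were made. There are at most $C\lambda(J_1+J_2)$ such edges.
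Altogether, $\Gamma_2$ has at most
\begin{equation*}
C X^4 n^{2/3}\log^8 n \leq n^{2/3}e^{C\sqrt{\log n}}
\end{equation*}
vertices.

It remains to show that the image $\gamma_2$ of $\gamma_0$ is
primitive. Let $S$ be a retained site of the first stage; there is at
least one.

Suppose that $S$ is a block, and let $f$ be a middle edge of $S$. Then
$\gamma_0$ crosses $f$ exactly once, and $f$ lies in no core or collar
of the first stage. Its image in $\Gamma_1$ lies outside the rooted
trees, and hence in no core or collar of the second stage. By Lemma
\ref{Sharing} (1), $\gamma_2$ crosses the image of $f$ exactly once.

Suppose that $S$ is a run. Let $f$ be a middle edge of the shortened
run, and let $f'$ be a middle edge of its return arc. Both edges are at
distance at least $9\lambda$ from the ends of $S$. They therefore lie
in no core, in no collar and on the circle of no other run, and they
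take no part in the folding of Construction \ref{Wrap}. If we begin
$\gamma_0$ at $f$, then
\begin{equation*}
\gamma_0 = (f x f' y)^i f v,
\end{equation*}
where $f x f' y$ is the circle of $S$, and $x$, $y$ and $v$ cross
neither $f$ nor $f'$. As before, neither stage identifies $f$ or $f'$
with another edge, so $\gamma_2$ has the same form.

In both cases $\gamma_2$ is primitive by Lemma \ref{Primitive}, and it
is labelled by a cyclic permutation of $w$.
\end{proof}

\begin{rem}
We explain why there are two stages, and where the exponent comes from.
The Distribution Lemma needs a wide choice of entries and exits, and we
cannot prevent the chosen positions from lying deep inside runs. The
keys of such positions are long. They are, however, periodic until
their last letter, so a given word of length $2\lambda$ occurs at most
once at each depth of a tree. This is what allows the second stage to
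use short keys, after which no long paths remain. Up to factors
$n^{o(1)}$, the covers contribute $L + n/\lambda$ vertices, and the
neighbourhoods of the entries and exits contribute $\lambda n/L$. The
three terms are equal when $\lambda = n^{1/3}$ and $L = n^{2/3}$.
\end{rem}

\end{document}
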